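\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\Sep}{\mathcal S}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Conjugacy \& shape in polygonal billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The billiard subshift of a polygon is the closure of the set of itineraries of its orbits. We show that this subshift, taken as an abstract dynamical system, determines an irrational polygon up to similarity. Flow equivalence already suffices, and every conjugacy is a relabelling of the sides followed by a power of the shift. For a rational polygon the subshift determines the unfolded surface up to an affine map.
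\end{abstract}

\maketitle

\section{Introduction}

Label the sides of a polygon $P$ and record the labels met by each billiard orbit. The closure of these itineraries is a subshift $X_P$, the usual compact model of the discontinuous billiard map \cite{K}. Our subject is the isomorphism problem for these systems: {\em does the topological conjugacy class of $X_P$ determine the shape of $P$}? This is the polygonal form of a question attributed to Guillemin, whether smooth convex tables with conjugate billiard maps are similar; see \cite{KK}, which answers it for pairs of ellipses. The hypothesis is much weaker than equality of itineraries. A conjugacy is a block code of unknown radius. It need not match sides with sides, and it is not evident that it preserves their number. We also allow flow equivalence, which in addition forgets how many collisions an orbit makes.

For irrational polygons we solve the problem completely. If $P$ has an angle which is an irrational multiple of $\pi$, and $X_Q$ is flow equivalent to $X_P$, then $Q$ is similar to $P$ (Theorem \ref{t-main}). No convexity, genericity or ergodicity is assumed. Every conjugacy comes from a similarity and a power of the shift (Theorem \ref{t-conj}), which determines the automorphism group of $X_P$ (Corollary \ref{c-aut}). For rational $P$ we show that the unfolded surfaces of $P$ and $Q$ are affinely equivalent (Theorem \ref{t-rat}). This leaves countably many possible shapes for $Q$, and only that of $P$ if its surface has no hidden symmetries (Corollary \ref{c-rat}). The rational case really is different: the square has exotic automorphisms, and its subshift is flow equivalent to that of the isosceles right triangle (Propositions \ref{p-ex1}, \ref{p-ex2}). We leave open whether rational polygons with hidden symmetries and {\em conjugate} subshifts must be similar or affinely similar.

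Earlier rigidity theorems for polygons compare the itineraries themselves. Bobok and Troubetzkoy \cite{BT1,BT2,BT3} recover a rational polygon from one generic orbit, or from its periodic orbits. Duchin, Erlandsson, Leininger and Sadanand \cite{DELS} proved that cyclically labelled polygons with the same itineraries are similar, or else right-angled and affinely equivalent. They raise the unmarked problem, and the results of \cite{CCDLO} allow the labels to be permuted arbitrarily. In our terms this is the case of a conjugacy of radius zero. Flow equivalence in a single direction, that is for interval exchanges, is studied in \cite{SS}. Theorem \ref{t-main} is closer in spirit to Marcus' rigidity theorem for horocycle flows \cite{M}.

We start from the idea of \cite{BT2}: an equivalence of codes sends parallel orbits to parallel orbits, and the transverse measure it transports records lengths. There parallelism is deduced from the cyclic order of the sides, which a conjugacy has no reason to respect. We obtain it by counting separatrices on average over directions (Proposition \ref{p-par}); for counts of this kind see \cite{GR}. In the rational case we then use unique ergodicity, as in \cite{BT2}. In the irrational case we replace it by repeated subdivision of thin beams (Proposition \ref{p-lin}). The use of asymptotic pairs as invariants is standard, see for instance \cite{BD}, and triangles spanned by corners are also compared in \cite{DELS}.

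\section{Polygonal Billiards}

All polygons are compact and simply connected, with no angle equal to $\pi$. We refer to \cite{MT} for the standard facts of this section. An orbit is {\em regular} if it never meets a corner. A {\em generalized diagonal} is an orbit segment from a corner to a corner; the sides are included. There are infinitely many of them, and finitely many of bounded length. The time taken by $n$ consecutive collisions lies between $cn-C$ and $Cn$. The letters $c,C$ denote positive constants which depend only on the polygons and on the equivalence under study.

Let $D_P$ be the group generated by the linear parts of the reflections in the sides. The polygon is {\em rational} if $D_P$ is finite, of order $2N_P$. Otherwise it is {\em irrational}; then some angle is an irrational multiple of $\pi$, and the rotations in $D_P$ are dense. Gluing the copies $gP$, $g\in D_P$, along their sides and deleting the corners gives a connected translation surface $R_P$, on which $D_P$ acts affinely. The phase space of the billiard flow is $(R_P\times S^1)/D_P$.

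The {\em class} of a direction is its $D_P$-orbit. We call $\theta\in S^1$ {\em exceptional} if it is the direction of a generalized diagonal on $R_P$, or is fixed by a reflection in $D_P$. The exceptional directions form a countable union of classes. If $\theta$ is non-exceptional, the phase points of its class are identified with $R_P$. Each orbit of this class is then either regular and non-periodic, or a {\em separatrix}, that is, a half-infinite orbit which ends at a corner ({\em incoming}) or starts at one ({\em outgoing}). Incoming separatrices are parametrized by their corner and their angle there. The parameter space $\Sep_P$ is a union of intervals of total length $|\Sep_P|=(k-2)\pi$, where $k$ is the number of sides.

\begin{theorem}\label{t-gkt}\cite{GKT} Consider a forward orbit which starts on $\partial P$ and meets no corner. If its sequence of sides is periodic, the orbit is periodic. Otherwise no other forward orbit has this sequence.\end{theorem}

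\begin{theorem}\label{t-kms}\cite{KMS} If $P$ is rational, the flow on $R_P$ in direction $\theta$ is uniquely ergodic for almost every $\theta$.\end{theorem}

\section{Coding by sides}

A regular orbit with a marked collision gives a sequence of sides $\omega=(\omega_j)_{j\in\bbz}$. Let $X_P$ be the closure of the set of these sequences, and $\sigma$ the shift. All elements of $X_P$ are called {\em codes}. The {\em future} and the {\em past} of $\omega$ are $\omega_{[0,\infty)}$ and $\omega_{(-\infty,0]}$.

Fix a triangulation of $P$ by diagonals. Its dual graph is a tree, so two consecutive letters determine the triangles crossed between the two collisions. Hence a finite or infinite word of $X_P$ unfolds to a chain of triangles in the plane, its {\em sleeve}. Let $E_j$ be the copy of the side $\omega_j$ in the sleeve. Each edge to be crossed has a left and a right endpoint. An oriented line {\em follows} the word, i.e.\ is an unfolded orbit with this itinerary, exactly when the left vertices are strictly on its left and the right vertices strictly on its right. If the non-strict inequalities hold, it {\em weakly follows} the word.

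The lines following a finite word form a nonempty open set. This set is convex in the coordinates given by the foot point on $E_0$ and the tangent of the angle with the normal. Its closure is the set of lines weakly following the word. Two words which agree up to some letter and then differ determine the vertex at which they {\em split}: it is common to the two edges by which their sleeves leave the last shared triangle.

For two lines, let $\Delta_j$ be the difference of their signed distances to the midpoint of $E_j$.

\begin{lemma}\label{l-angle} If $m$ is large and two lines weakly follow $\omega_{[0,m]}$, the angle between them is at most $C(|\Delta_0|+|\Delta_m|)/m$. In particular it is at most $C/m$.\end{lemma}
\begin{proof} The vector joining the midpoints of $E_0$ and $E_m$ has length $d\ge cm-C$. Both lines meet $E_0$ and $E_m$, so they make small angles $\psi,\hat\psi$ with this vector. Finally $|\Delta_m-\Delta_0|=d\,|\sin\psi-\sin\hat\psi|$.\end{proof}

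By compactness every code is weakly followed by some line, which we call a line of the code. By Lemma \ref{l-angle} its direction is determined by the future alone, or by the past alone, and depends continuously on the code. In particular every code has a class.

\begin{proposition}\label{p-line} If the future of $\omega$ is not periodic, exactly one line weakly follows it, and the lines of codes agreeing with $\omega$ on $[0,n]$ converge to this line as $n\to\infty$. The same holds for the past. It also holds for the whole of a non-periodic code, with $[-n,n]$ in place of $[0,n]$.\end{proposition}
\begin{proof} Two such lines would be parallel, and all lines strictly between them would follow the word in question. By Theorem \ref{t-gkt} these lines would be periodic orbits, so the word would be periodic. Convergence follows from uniqueness and compactness.\end{proof}

Let $\omega$ be non-exceptional. A line of $\omega$ contains at most one vertex of the sleeve, since two would give a generalized diagonal. So both tails of $\omega$ are followed by true orbits. By Theorem \ref{t-gkt} neither tail is eventually periodic, and thus the line is unique. If it contains no vertex, $\omega$ is the code of a regular orbit. Otherwise we call $\omega$ {\em singular} and denote the vertex by $z(\omega)$; then $\omega$ is the limit of the codes of regular parallel lines approaching from one side.

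In this way each incoming separatrix has two {\em continuations}, which are codes with a common left half that split at the corner. Conversely, by Proposition \ref{p-line}, two different codes with a common left half, one of them non-exceptional, are the two continuations of an incoming separatrix. The same applies to outgoing separatrices and right halves.

\section{Flow Equivalence}

\begin{definition} Two subshifts are {\em conjugate} if some homeomorphism between them commutes with the shifts. They are {\em flow equivalent} if some homeomorphism between their mapping tori takes orbits to orbits and preserves their orientation.\end{definition}

\begin{theorem}\label{t-ps}\cite{PS}, \cite[Section 4]{BCE} Flow equivalent subshifts contain clopen sets, meeting every orbit, whose first return maps are topologically conjugate.\end{theorem}

From now on we fix such sets $Y_P\subset X_P$, $Y_Q\subset X_Q$ and a conjugacy $h\colon Y_P\to Y_Q$ of the return maps. A conjugacy of subshifts is the case $Y_P=X_P$, $Y_Q=X_Q$. All our statements apply also to $h^{-1}$, and with time reversed.

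The {\em returns} of $\omega$ are the $j$ with $\sigma^j\omega\in Y_P$. They have bounded gaps, and $h$ matches the returns of $\omega$ with those of $h\omega$, in order. By uniform continuity there are $r$ and $c_0\in(0,1]$ such that $h$ and $h^{-1}$ have the following property.
\begin{itemize}
\item[(H)] Let $\omega\in Y_P$ and $\hat\omega\in X_P$ agree on $[-m,n]$, where $r\le m,n\le\infty$. Then they have the same returns in $[-m+r,n-r]$. The corresponding returns of $h\omega$ and $h\hat\omega$ coincide, and $h\omega,h\hat\omega$ agree between these returns and on $[-c_0m,c_0n]$.
\end{itemize}
The map $h$ preserves periodicity, and also eventual periodicity of each tail, since the latter means being asymptotic to a periodic orbit. So if $\omega$ is non-exceptional, the line of $h\omega$ is determined by either half of $h\omega$.

Fix an integer $\rho\ge r/c_0$. A {\em window} is a word $w=\omega_{[-\rho,\rho]}$ with $\omega\in Y_P$, and $[w]\subset Y_P$ is its cylinder set. The word $(h\omega)_{[-r,r]}$ is the same for all $\omega\in[w]$. The {\em chart} of $w$ is obtained by fixing in the plane the sleeve of this word and the sleeve of $w$. In the chart $\omega$ has a direction $\theta$ and $h\omega$ has a direction $\theta'$. If $\omega$ is non-exceptional we put $y=\langle v,\theta^\perp\rangle$, where $v$ is any point of the line of $\omega$ and $\theta^\perp$ is the left normal. We define $y'$ in the same way from $h\omega$.

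Let $\Theta(w)$ be the open arc of directions of the lines following $w$. For $\theta\in\Theta(w)$ let $I(w,\theta)$ be the open interval of their $y$-coordinates. A point of $I(w,\theta)$ is a {\em forward cut} if its orbit runs into a corner in the future; {\em backward cuts} are defined likewise. If $\theta$ is non-exceptional, no point is a cut of both kinds, and by Theorem \ref{t-gkt} each kind is dense. The two codes over a cut agree on a half-line containing $[-\rho,\rho]$, so their images have the same line. Thus for such $\theta$ the quantities $\theta'$ and $y'$ are functions of $y\in I(w,\theta)$. They are continuous by Proposition \ref{p-line}.

\begin{proposition}\label{p-par} For every window $w$ there is a continuous strictly monotone function $F_w$ on $\Theta(w)$ such that $\theta'=F_w(\theta)$ for all codes in $[w]$ with direction $\theta\in\Theta(w)$.\end{proposition}
\begin{proof} Let $o(\theta)$ be the oscillation of $\theta'$ on $I(w,\theta)$. We first show that $o=0$ almost everywhere. Fix a compact set $K\subset\Theta(w)$ of non-exceptional directions, and $\eps\in(0,1)$.

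A forward cut has {\em age} $s$ if its orbit reaches the corner between the collisions $s$ and $s+1$. A cut is determined by its age and its separatrix $\varphi\in\Sep_P$. For a fixed age, its direction is a piecewise isometric function of $\varphi$. Hence for every $s$ and every measurable $B\subset\Sep_P$,
\begin{equation}\label{e-count}
\int_K\#\{\text{cuts in $I(w,\theta)$ of age $s$ with }\varphi\in B\}\,d\theta\le|B|.
\end{equation}
Remove from $I(w,\theta)$ the forward cuts of age less than $n$. The codes over one of the remaining intervals $J$ agree on $[-\rho,n]$. By (H) and Lemma \ref{l-angle}, $\theta'$ oscillates by at most $C/n$ on $J$. We improve this bound for most $J$ by making both terms in Lemma \ref{l-angle} small.

First, for large $n$ we have $|\Delta_0|<\eps^2$ for the images of any two codes over the same $J$, uniformly in $\theta\in K$. Otherwise compactness would give two codes with direction in $K$, agreeing on $[-\rho,\infty)$, whose images have different lines.

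Second, take a non-exceptional separatrix $\varphi$, and shift its code to the last return which is at least $\rho$ collisions before the corner. By (H) and Proposition \ref{p-line} there is a least $m(\varphi)\ge\rho$ such that $|\Delta_0|<\eps^2$ for the images of any two non-exceptional codes agreeing with it on $[-m(\varphi),\rho]$. Choose $m$ so that $B=\{\varphi\colon m(\varphi)>m\}$ satisfies $|B|<\eps$.

Suppose that $n$ is large and that the lower endpoint of $J$ is a cut of age $s\ge\eps n$ with $\varphi\notin B$. The codes over $J$ then have a common return $j\ge s-C$ to which the last estimate applies. It corresponds to a common return $j'\ge c\eps n$ of the images, and $|\Delta_{j'}|<\eps^2$. By Lemma \ref{l-angle} the oscillation on $J$ is at most $C\eps/n$.

The other intervals are the lowest one, those with $s<\eps n$, and those with $\varphi\in B$. Summing the oscillations and using (\ref{e-count}) gives
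$$\int_K o\,d\theta\le\frac{C\eps}{n}\bigl(|K|+n|\Sep_P|\bigr)+\frac Cn\bigl(|K|+(\eps n+1)|\Sep_P|+\eps n\bigr).$$
Letting $n\to\infty$ and then $\eps\to0$, we get $o=0$ almost everywhere on $K$, hence on $\Theta(w)$.

Any two parallel regular orbits following $w$ are limits of pairs of parallel regular orbits with $o=0$. So on regular orbits $\theta'$ is a function $F_w$ of $\theta$. This function is continuous because the code is continuous at regular orbits. The formula extends to the other codes by density.

It remains to prove that $F_w$ is locally injective. It is constant on no arc, since $h$ is open and every nonempty open set of codes contains a whole arc of directions. The codes near a given regular one are mapped into a single window $w'$ of $Q$. The part already proved, applied to $h^{-1}$, shows that locally $F_w$ takes each value in $\Theta(w')$ at most once. This covers all values but the two endpoints. A continuous function which is constant on no arc and takes some value twice must take a whole interval of values twice. Hence $F_w$ is locally injective.
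\end{proof}

\begin{lemma}\label{l-prop} Let $f$ be a function on the codes in $Y_P$ of a given non-exceptional class. If $f$ is invariant under the return map, and depends only on the window and on the direction in its chart, then $f$ is constant.\end{lemma}
\begin{proof} Let $\theta$ represent the class. Every $x\in R_P$ has an infinite half-orbit in direction $\theta$, forward or backward. This half-orbit follows windows, and $f$ has the same value at all of them. So we get a function on $R_P$ which takes every value of $f$. It is locally constant, because the orbits of nearby points follow one of the same windows. Since $R_P$ is connected, it is constant.\end{proof}

We call a direction, or a code with this direction, {\em good} if its class is non-exceptional and $h$ maps all codes of this class in $Y_P$ to non-exceptional codes. By Proposition \ref{p-par} all but countably many directions are good. Apply Lemma \ref{l-prop} to the class of $h\omega$, and then do the same for $h^{-1}$. We see that $h$ induces a bijection between the good classes of $P$ and of $Q$. By (H) it also induces bijections between their regular orbits, their incoming separatrices and their outgoing separatrices. For a good singular $\omega\in[w]$ we write $z'=z(h\omega)$, as a point of the chart. The two codes over a cut give the same pair $z,z'$.

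\begin{corollary}\label{c-mono} For good $\theta$ the function $y\mapsto y'$ is strictly monotone on $I(w,\theta)$.\end{corollary}
\begin{proof} Two images with the same line agree on $(-\infty,r]$ or on $[-r,\infty)$. By (H) for $h^{-1}$ their preimages agree on a half-line, so they have the same $y$. Thus the function is continuous and injective.\end{proof}

\begin{lemma}\label{l-corner} There is an $r_1$ such that, for good singular $\omega\in[w]$, the point $z'$ is determined by $w$, the word of $\omega$ between the window and the corner, and the words within $r_1$ collisions of the corner of both continuations of its incoming separatrix.

In particular, turn the line about $z$ and let its direction tend to $\theta_0$ from one side through good values. Then $z'$ is eventually constant. If $\theta_0$ is good, $z'$ is constant on the good directions in a neighborhood of $\theta_0$.\end{lemma}
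\begin{proof} Shift both continuations to the last return which is at least $\rho$ collisions before the corner. Their images have the same past. By uniform continuity of $h^{-1}$ they differ at a bounded index, and $z'$ is the vertex at which they split. By (H) the words of the images up to this index are determined by words of bounded length in $P$. Again by (H), the position of their sleeves in the chart is determined by the word of $\omega$ between the two returns. When the line is turned, each of these finite words stabilizes on either side of $\theta_0$. It does not change at a non-exceptional $\theta_0$.\end{proof}

The last result of this section passes from lines to points.

\begin{proposition}\label{p-aff} Assume that for every window $w$ and almost every good $\theta\in\Theta(w)$, $y'$ is an affine function of $y$ on $I(w,\theta)$. Then there is a bijection $\Psi$ from the good phase points of $P$ to those of $Q$ such that:
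\begin{itemize}
\item[(i)] $\Psi$ maps each orbit onto the orbit assigned to it by $h$;
\item[(ii)] near each good phase point, in unfolded coordinates, $\Psi$ is the action of one invertible affine map $A$ on foot points and directions;
\item[(iii)] for each good $\theta$, $\Psi$ induces an affine homeomorphism $\Psi_\theta\colon R_P\to R_Q$, defined up to composition with $D_Q$.
\end{itemize}\end{proposition}
\begin{proof} Fix $w$ and a good $\theta_1\in\Theta(w)$. The corners of the forward cuts in any subinterval of $I(w,\theta_1)$ go to infinity inside a strip of direction $\theta_1$, and have different $y$. So three of them, $z_1,z_2,z_3$, are not collinear. By Lemma \ref{l-corner} these cuts persist, with the same $z_i$ and $z_i'$, for all good $\theta$ in a neighborhood $U$ of $\theta_1$. Let $A$ be the affine map with $Az_i=z_i'$.

Suppose $\theta\in U$ and $y'=\lambda y+\beta$ on $I(w,\theta)$; here $\lambda\ne0$. The identity
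$$\langle Av,F_w(\theta)^\perp\rangle=\lambda\langle v,\theta^\perp\rangle+\beta$$
holds for $v=z_1,z_2,z_3$, hence for all $v$. Two such values of $\theta$ show that $A$ is invertible. The identity says that $A$ maps the line of $\omega$ to the line of $h\omega$. By continuity this is true for all good $\theta\in U$. Every cut persists when $\theta$ is perturbed, so $z'$ and $Az$ both lie on several image lines of different directions. Therefore $z'=Az$ for every cut. As forward cuts correspond to forward cuts, $A$ respects the orientation of the lines.

The map $A$ is determined by the corners of the cuts near any one line. So it does not change when we pass from one return of an orbit to another. Define $\Psi$ on a regular orbit or a separatrix by applying $A$ to its line or half-line. Then $\Psi$ is a bijection and (i) holds.

Given a good phase point with foot point $x$, choose a window on an infinite half of its orbit. The segment from this window to $x$ avoids the corners, and so does the corresponding segment ending at $Ax$. Hence the same chart and the same $A$ serve all nearby good phase points, which proves (ii). Identifying the phase points of one class with $R_P$, resp.\ $R_Q$, we get a locally affine bijection between connected translation surfaces. This proves (iii).\end{proof}

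\section{Irrational Polygons - Preparatory Results}

In this section $P$ is irrational and $Q$ is arbitrary. Our aim is to verify the hypothesis of Proposition \ref{p-aff}. We begin by showing that $h$ preserves angles.

\begin{lemma}\label{l-kappa} There is a $\kappa>0$ such that every $F_w$ is affine with slope $\pm\kappa$.\end{lemma}
\begin{proof} The measure $|dF_w|$ has no atoms. Let $\theta$ be non-exceptional and $\omega\in[w]$ a code of its class. Transport the germ of $|dF_w|$ at the direction of $\omega$ to the point $\theta$, using the identification of the chart with a piece of $R_P$. Passing to the next return changes both charts by isometries which are locally constant in $\omega$. So by Lemma \ref{l-prop} the transported germ $\nu^\theta$ does not depend on $\omega$. Moreover $\nu^{g\theta}=g_*\nu^\theta$ for $g\in D_P$.

On a small arc $U$, one transported measure $\nu$ has germ $\nu^\theta$ at every non-exceptional $\theta$. For a rotation $g\in D_P$ the measures $\nu$ and $g_*\nu$ agree on $U\cap gU$ away from a countable set, hence everywhere on it. These rotations are dense, so $\nu$ is a multiple $\kappa>0$ of Lebesgue measure. Every class meets $U$, so $|dF_w|=\kappa\,d\theta$ for all $w$. Since $F_w$ is monotone, the lemma follows.\end{proof}

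\begin{lemma}\label{l-one} $\kappa=1$.\end{lemma}
\begin{proof} Let $f$ be the bijection between the good incoming separatrices of $P$ and $Q$. By Lemmas \ref{l-corner} and \ref{l-kappa} it is locally affine with slope $\pm\kappa$. Thus $|\Sep_Q|=\kappa|\Sep_P|$, and $\kappa$ is rational.

Take a corner of $P$ whose angle $\alpha$ is an irrational multiple of $\pi$. For $\varphi\in\bbr/2\alpha\bbz$ let $s(\varphi)=s(-\varphi)$ be the incoming separatrix at angular position $\varphi$ in the unfolding about this corner. Its two continuations leave at the positions $\varphi\pm\pi$. Call two different incoming separatrices {\em neighbors} if they have continuations with the same outgoing separatrix. The neighbors of $s(\varphi)$ are $s(\varphi\pm2\pi)$, and $f$ preserves this relation.

Let $s(\varphi)$ be good. Then $\varphi\notin\pi\bbz+\alpha\bbz$, so the separatrices $s(\varphi+2\pi n)$, $n\in\bbz$, are all different. Their images form a chain of different neighbors. Hence they end at one corner of $Q$, of angle $\alpha'$ say, and with the analogous notation there is a unique $\tilde f(\varphi)\in\bbr/2\alpha'\bbz$ such that
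$$f(s(\varphi+2\pi n))=s'(\tilde f(\varphi)+2\pi n),\qquad n\in\bbz.$$
The corner is locally constant in $\varphi$ and invariant under the irrational rotation $\varphi\mapsto\varphi+2\pi$, so it is constant. The map $\tilde f$ is locally affine with slope $\pm\kappa$, and $\tilde f(\varphi+2\pi)=\tilde f(\varphi)+2\pi$.

Consequently $\exp(\pi i\tilde f/\alpha')$ is a measurable eigenfunction of this rotation. It is therefore almost everywhere a constant multiple of $\exp(\pi im\varphi/\alpha)$ for some $m\in\bbz$. Comparing slopes and eigenvalues, we get
$$\frac{\kappa}{\alpha'}=\frac{|m|}{\alpha},\qquad\frac{\pi}{\alpha'}-\frac{m\pi}{\alpha}\in\bbz.$$
So $m\ne0$ and $(|m|/\kappa-m)\pi/\alpha$ is an integer. As $\kappa$ is rational and $\pi/\alpha$ is not, $|m|/\kappa=m$. Thus $\kappa=1$.\end{proof}

From now on we place the sleeves in $Q$ so that every $F_w$ is the identity. If we move to another return of a good code, keeping its sleeve fixed, the normalized sleeve of its image is merely translated.

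Let $\gamma$ be a generalized diagonal from $p$ to $q$, with direction $\theta_\gamma$. For $\theta$ near $\theta_\gamma$ consider the beam of lines of direction $\theta$ which cross $\gamma$. Let $\omega_p,\omega_q$ be the codes of its boundary lines, taken as limits from inside. When $\theta\to\theta_\gamma$ from one side, all codes of the beam converge to a single code $\omega_\gamma$. Fix a return of $\omega_\gamma$, and in its chart put $p'=z(h\omega_p)$, $q'=z(h\omega_q)$.

\begin{lemma}\label{l-diag} For good $\theta$ close enough to $\theta_\gamma$ on the chosen side, $p'$ and $q'$ do not depend on $\theta$, and $q'-p'$ is a multiple of $q-p$.\end{lemma}
\begin{proof} The first claim is Lemma \ref{l-corner}. In the sleeve of $\omega_\gamma$ one of $p,q$ is a left vertex and the other a right vertex, and the only line of $\omega_\gamma$ passes through both. If $\omega_\gamma$ were periodic, the sleeve would be invariant under a translation along this line. There would then be three collinear vertices which are, in order, left, right and left. No line follows a word containing them, a contradiction.

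So $h\omega_\gamma$ is not periodic either. By Proposition \ref{p-line} the lines of $h\omega_p$ and $h\omega_q$ converge to its unique line, whose direction is $\theta_\gamma$. This line contains $p'$ and $q'$.\end{proof}

\begin{corollary}\label{c-incr} For good $\theta$ the function $y\mapsto y'$ is increasing on $I(w,\theta)$.\end{corollary}
\begin{proof} By Lemma \ref{l-prop} the sense of monotonicity depends only on the class of $\theta$. By continuity it is locally constant on the good directions. Every class is dense, so it is constant. Now apply Lemma \ref{l-diag} to a long $\gamma$ and a return in its middle. By (H), $p'$ lies far in the past and $q'$ far in the future. Thus $q'-p'$ is a positive multiple of $q-p$. So for $\theta$ near $\theta_\gamma$ the two boundary lines of the beam have the same order as their images.\end{proof}

When a line is turned about a corner $z$, the point $z'$ could a priori jump at an exceptional direction. The next lemma excludes this for long lines.

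\begin{lemma}\label{l-jump} There is an $L>0$ with the following property. Let $z$ be a point of the chart of $w$ and let $V\subset\Theta(w)$ be an arc. Suppose that for every $\theta\in V$ the line through $z$ with direction $\theta$ follows $w$, and then runs for a length at least $L$ before meeting its first corner, at $z$. Then $z'$ is the same for all good $\theta\in V$.\end{lemma}
\begin{proof} Only finitely many rays arriving at a corner of $P$ have a continuation which meets another corner within $r_1+1$ collisions. Choose $L$ greater than the length of each of these rays which is a generalized diagonal, and large compared with $\rho$, $r_1$ and the constants in (H).

The word from the window to $z$ is constant on $V$. By Lemma \ref{l-corner}, $z'$ can change only at the finitely many directions of the rays just described. Let $\theta_0$ be one of them, interior to $V$, and let $z'_+,z'_-$ be the values of $z'$ on its two sides. By the choice of $L$, the line $\ell$ through $z$ with direction $\theta_0$ is an infinite backward orbit. Since it ends at a corner, its code is not eventually periodic (Theorem \ref{t-gkt}).

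As $\theta\to\theta_0$ from either side, the codes up to $z$ converge to the code of $\ell$. By (H) their images converge on $(-\infty,m]$ to one sequence $\eta$. Since $L$ is large, we may take $m$ large, with $z'_\pm$ well beyond the $m$-th side. By Proposition \ref{p-line} the image lines converge to a single line $\ell'$. It has direction $\theta_0$ and contains $z'_+$ and $z'_-$.

No vertex of the sleeve of $\eta$ lies on $\ell'$. Indeed, the lines through $z'_+$ with $\theta>\theta_0$ and through $z'_-$ with $\theta<\theta_0$ would pass such a vertex on opposite sides, although both follow the part of $\eta$ containing it. So $\ell'$ is a true orbit along $\eta$. Let $z'_*$ be the first corner it meets. This point is not later than $z'_+$ or $z'_-$.

Suppose that $z'_*$ is earlier than $z'_+$. For good $\theta=\theta_0+\eps$ with small $\eps>0$, the line through $z'_*$ with direction $\theta$ is an incoming separatrix of $Q$. Its code converges on $(-\infty,m]$ to $\eta$ as $\eps\to0$. As $m$ is large, its preimage is a forward cut in $I(w,\theta)$ whose past converges to that of $\ell$. By Lemma \ref{l-corner} for $h^{-1}$, the corner $z_*$ of this cut is independent of small $\eps$. Hence $z_*$ lies on $\ell$, and it is not earlier than $z$, the first corner of $\ell$. Since $\langle\theta_0,\theta^\perp\rangle=-\sin\eps$, we obtain
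$$\langle z_*-z,\theta^\perp\rangle\le0<\langle z'_*-z'_+,\theta^\perp\rangle.$$
This contradicts Corollary \ref{c-incr}. So $z'_+=z'_*$, and in the same way $z'_-=z'_*$.\end{proof}

Let $\theta$ be good and let $y_1<y_2$ be forward cuts in $I(w,\theta)$, with corners $p,q$ and image corners $p',q'$. We say that they bound a {\em $\delta$-beam} if $y_2-y_1<\delta$, both corners are farther than $1/\delta$ from the window, and the lines between them meet no corner $v$ after the window with $\langle v,\theta\rangle<\max\{\langle p,\theta\rangle,\langle q,\theta\rangle\}$.

\begin{lemma}\label{l-beam} There is a $\delta>0$ such that for every $\delta$-beam, $q'-p'$ is a positive multiple of $q-p$.\end{lemma}
\begin{proof} Take $\delta$ smaller than the length of every generalized diagonal. Then $pq$ is not perpendicular to $\theta$, and we may name the corners so that $p$ is the earlier one. The segment $\gamma=pq$ is a generalized diagonal. It is the diagonal of a rectangle which has two sides parallel to $\theta$ and no corner in its interior. The codes $\omega_p,\omega_q$ agree from the window up to $q$. So $q'-p'$ may be computed in the chart of any return whose window lies in this range.

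Fix $L_1$ so large that, if $|\gamma|\ge L_1$, some such window lies within the span of the rectangle at distance more than $L$ from both ends. In this case turn $\theta$ towards $\theta_\gamma$. The lines through $p$ and $q$ remain inside the rectangle and continue to follow this window. By Lemma \ref{l-jump} and its time reversal, $q'$ and $p'$ do not move. By Lemma \ref{l-diag}, $q'-p'$ is a multiple of $q-p$.

There are finitely many generalized diagonals with $|\gamma|<L_1$. For each of them, and each side of $\theta_\gamma$, fix a return of $\omega_\gamma$ whose window precedes $p$. If $\delta$ is small, this return comes after $w$, and $\theta$ is so close to $\theta_\gamma$ that Lemma \ref{l-diag} applies directly.

In both cases the multiple is positive by Corollary \ref{c-incr}.\end{proof}

\begin{proposition}\label{p-lin} For every window $w$ and every good $\theta\in\Theta(w)$, $y'$ is an affine function of $y$ on $I(w,\theta)$.\end{proposition}
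\begin{proof} Let $y_0\in I(w,\theta)$ not be a forward cut. Among the finitely many forward cuts whose corners satisfy $\langle z,\theta\rangle\le T$, take the nearest ones $y_1<y_0<y_2$. As $T\to\infty$ they tend to $y_0$ and their corners $p,q$ tend to infinity. So for large $T$ they bound a $\delta$-beam, and $q'-p'=\lambda(q-p)$.

Let $z$ be a first corner met by the interior of this beam. It divides the beam into two $\delta$-beams, so
$$z'-p'=\lambda_1(z-p),\qquad q'-z'=\lambda_2(q-z).$$
The point $z$ lies strictly between the two boundary lines and is not earlier than $p$ or $q$. Hence $p,z,q$ are not collinear, and adding the two equations gives $\lambda_1=\lambda_2=\lambda$.

Repeat this in both parts. Every forward cut in $(y_1,y_2)$ is reached after finitely many steps. Therefore $z'-p'=\lambda(z-p)$ for all of them. They are dense, so $y'$ is affine on $(y_1,y_2)$.

By time reversal, $y'$ is also affine near every point which is not a backward cut. No point is a cut of both kinds. Thus $y'$ is locally affine on the interval $I(w,\theta)$, and hence affine.\end{proof}

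\section{Irrational Polygons - Main Results}

\begin{theorem}\label{t-main} Let $P$ be an irrational polygon and $Q$ any polygon. If $X_P$ and $X_Q$ are flow equivalent, then $P$ and $Q$ are similar. More precisely, there is a similarity $G\colon P\to Q$ which maps each good regular orbit to the orbit assigned to it by $h$.\end{theorem}
\begin{proof} By Proposition \ref{p-lin} we may apply Proposition \ref{p-aff}. In the normalized charts each of its maps $A$ fixes an arc of directions, so it is a similarity. For good $\theta$ let $\pi_\theta\colon R_P\to Q$ be $\Psi_\theta$ followed by the projection to $Q$. The pairs $(x,\theta)$ and $(gx,g\theta)$ are the same phase point, so
\begin{equation}\label{e-equi}\pi_{g\theta}\circ g=\pi_\theta,\qquad g\in D_P.\end{equation}

Fix a good $\theta_1$. By Proposition \ref{p-aff}(ii), for all good $\theta$ in a neighborhood $U$ of $\theta_1$ the maps $\Psi_\theta$ can be chosen to agree on an open set. They are affine, so they agree everywhere. Thus $\pi_\theta=\pi_{\theta_1}$ for good $\theta\in U$. By (\ref{e-equi}), $\pi_{\theta_1}$ is invariant under all sufficiently small rotations in $D_P$. A dense subgroup of the circle is generated by its elements in any neighborhood of the identity. Hence $\pi_{\theta_1}$ is invariant under all rotations in $D_P$. The rotated copies of $U$ cover the circle, so (\ref{e-equi}) gives $\pi_\theta=\pi_{\theta_1}$ for every good $\theta$. Using (\ref{e-equi}) once more, $\pi_{\theta_1}$ is invariant under all of $D_P$. It therefore descends to a map $G$ from $P$, minus its corners, to $Q$.

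Near an interior point of $P$, the map $G$ is a similarity, possibly followed by a fold along a side of $Q$. Where there is no fold, $\Psi$ is the action of $G$ on phase points. A fold would give two interior points with the same interior image. Then $\Psi$ would map the good directions at each of them onto all but countably many directions at this image, contradicting injectivity. So $G$ is locally a similarity on the connected interior of $P$, and hence is the restriction of one similarity of the plane. Since $\Psi$ is onto, $G(P)=Q$.\end{proof}

A similarity $G\colon P\to Q$ relabels the sides, and so induces a conjugacy $G_*\colon X_P\to X_Q$. Thus for irrational polygons, similarity, conjugacy and flow equivalence are the same relation.

\begin{theorem}\label{t-conj} Let $P$ be irrational. Every conjugacy $h\colon X_P\to X_Q$ has the form $\sigma^n\circ G_*$, where $n\in\bbz$ and $G\colon P\to Q$ is a similarity.\end{theorem}
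\begin{proof} After composing with $G_*^{-1}$, where $G$ is given by Theorem \ref{t-main}, we may assume that $Q=P$ and that $h$ maps each good regular code to a shift of itself. Fix a good $\theta$. Let $S_n$ be the set of points of $R_P$ through which passes a code $\omega$ of direction $\theta$ with $h\omega=\sigma^n\omega$. These sets are closed and invariant under the flow. They are disjoint, because two codes through one point share a tail which is not eventually periodic.

On a compact segment transverse to $\theta$ the sets $S_n$ cover all but countably many points. By Sierpi\'nski's theorem \cite{S}, a segment has no partition into at least two and at most countably many nonempty closed sets. So the segment lies in one $S_n$. Thus the $S_n$ are open and cover $R_P$, and $R_P=S_n$ for some $n$. The class of $\theta$ is dense in the circle, so its regular codes are dense in $X_P$. Hence $h=\sigma^n$.\end{proof}

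\begin{corollary}\label{c-aut} If $P$ is irrational, the automorphism group of $X_P$ is the direct product of the infinite cyclic group generated by $\sigma$ and the symmetry group of $P$.\end{corollary}
\begin{proof} The symmetries act faithfully on the sides, commute with $\sigma$, and have finite order, while $\sigma$ has infinite order. Now apply Theorem \ref{t-conj}.\end{proof}

\section{Rational Polygons}

\begin{theorem}\label{t-rat} Let $P$ be rational and let $X_Q$ be flow equivalent to $X_P$. Then $Q$ is rational and there is an affine homeomorphism $R_P\to R_Q$.\end{theorem}
\begin{proof} The polygon $Q$ is rational by Theorem \ref{t-main}, with the roles exchanged. Let $\theta$ be good and uniquely ergodic; by Theorem \ref{t-kms} almost every direction is of this kind. The transverse length measure on the image class is finite, non-atomic and invariant under the return map of $Y_Q$. Its pullback by $h$ is an invariant transverse measure for the flow on $R_P$ in direction $\theta$. So it is a multiple of the transverse length in $P$. In a chart this means $|dy'|=\lambda\,dy$. By Corollary \ref{c-mono}, $y'$ is affine in $y$, and Proposition \ref{p-aff} applies.\end{proof}

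Let $\Aff(R_P)\supset D_P$ be the group of affine homeomorphisms of $R_P$. It is countable, since an element is determined by the images of two non-parallel generalized diagonals. As in \cite{BT2}, two polygons with $N=2$ are {\em affinely similar} if they differ by a similarity and a stretch along one of the two directions of the sides. We say that two rational polygons have the same {\em shape} if they are similar, or have $N=2$ and are affinely similar.

\begin{corollary}\label{c-rat} Let $P$ be rational. The polygons $Q$ for which $X_Q$ is flow equivalent to $X_P$ have at most countably many shapes. If $\Aff(R_P)=D_P$, they all have the shape of $P$.\end{corollary}
\begin{proof} Let $\Phi\colon R_P\to R_Q$ be one of the maps $\Psi_\theta$, and put $D'=\Phi^{-1}D_Q\Phi$. This finite subgroup of $\Aff(R_P)$ determines the shape of $Q$. Indeed, an affine homeomorphism between two unfolded surfaces which conjugates their dihedral groups maps fixed sets to fixed sets, hence tiles to tiles. Its derivative conjugates the two linear groups. So it is a similarity if $N\ge3$, and it respects the two axes if $N=2$. This proves the first claim.

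If $\Aff(R_P)=D_P$, then $D'\subset D_P$ and every $\Psi_\theta$ equals $\Phi\circ g$ for some $g\in D_P$. Use $\Phi$ to identify the classes of $Q$ with the $D'$-orbits of directions. The bijection between good classes then sends each $D_P$-orbit to one of the $D'$-orbits contained in it. It misses only countably many classes of $Q$, which forces $D'=D_P$.\end{proof}

\section{Conjugacy versus flow equivalence}

Both Theorem \ref{t-main} and Theorem \ref{t-conj} fail for the square. The reason is that its subshift is pinched to finitely many periodic orbits in rational directions.

\begin{proposition}\label{p-ex1} The subshift of the square has an automorphism which is not of the form $\sigma^n\circ G_*$.\end{proposition}
\begin{proof} Let $X_1$ and $X_2$ be the closures of the sets of codes of orbits with slopes of absolute value at most $1$ and at least $1$ respectively. They are invariant and cover the subshift. In $X_1$ no two consecutive letters are horizontal sides, and in $X_2$ no two are vertical sides. So $\sigma^4$ is the identity on $X_1\cap X_2$. The map $h$ equal to $\sigma^4$ on $X_1$ and to the identity on $X_2$ is thus an automorphism. If $h=\sigma^n\circ G_*$, then $h^4=\sigma^{4n}$. This is impossible, because $h^4$ fixes some non-periodic codes and moves others.\end{proof}

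\begin{proposition}\label{p-ex2} The subshifts of the square and of the isosceles right triangle are flow equivalent, but not conjugate.\end{proposition}
\begin{proof} Only the square has a code of period two, so they are not conjugate.

The unit square and the triangle $\{0\le y\le x\le1\}$ both unfold to $\bbr^2/2\bbz^2$, with corners at $\bbz^2$. The classes of directions are represented by the first quadrant for the square, and by its image under the shear $(x,y)\mapsto(x+y,y)$ for the triangle. Pull the triangle back by this shear. Its edges then lie on the lines
$$y\in\bbz,\qquad x+y\in\bbz,\qquad x\in2\bbz,\qquad x+2y\in2\bbz,$$
while those of the square lie on $x\in\bbz$ and $y\in\bbz$.

For each of the two edge systems, take the closure of the set of sequences of edges of the torus crossed by regular lines with directions in the open quadrant. Call these subshifts $Z_1$ (square) and $Z_2$ (triangle). We pass from the first system to the second by adding the edges on $x+y\in\bbz$, removing those with $x$ odd, and adding those on $x+2y\in2\bbz$. Each step adds or removes diagonals of quadrilateral cells. Whether such a diagonal is crossed is determined by the two adjacent letters, so each step is a flow equivalence. We may therefore identify the mapping tori of $Z_1$ and $Z_2$.

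Each billiard subshift is a factor of its $Z_i$. Two elements of $Z_i$ with the same image have a horizontal or vertical direction, and are exchanged by the reflection fixing this direction. Each of them is then a limit of lines turned to either side of its direction. So its line cannot contain both a left and a right vertex, and it is the code of one of the two cylinders in this direction. The reflection does exchange these two cylinders.

Thus the mapping tori of both billiard subshifts arise from one space by gluing its two horizontal closed orbits together, and its two vertical ones, by orientation preserving homeomorphisms. The choice of these homeomorphisms does not matter. Indeed, an orientation preserving homeomorphism of a closed orbit is a product of homeomorphisms supported in short arcs. Each factor extends over a flow box with clopen cross section, disjoint from the other three closed orbits, to a flow equivalence of the whole space.\end{proof}

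\end{document}
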